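\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\area}{\operatorname{area}}

\title[Ergodicity in almost every direction]{Ergodicity in almost every direction for group extensions and random translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Kerckhoff--Masur--Smillie theorem on ergodicity in almost every direction from compact translation surfaces to all stationary families of infinite translation surfaces with a finite density of singularities, and we determine the eigenfunctions. This covers the random Ehrenfest wind-tree model and all probability-preserving extensions by \emph{cuts} over every compact surface. Finite area is no substitute for finite density: we construct a translation surface of finite area whose flow is recurrent in every direction and non-ergodic in almost every direction.
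\end{abstract}
\maketitle

\section{Introduction}

A translation surface is made by gluing plane polygons along parallel sides, and it carries a straight-line flow in each direction. On the square torus this flow is ergodic exactly when the slope is irrational. For other compact surfaces the basic result is that of Kerckhoff, Masur and Smillie: on every such surface, almost every direction is uniquely ergodic \cite{KMS}. Avila and Forni proved weak mixing for typical surfaces of genus at least two \cite{AF}. Arana-Herrera, Chaika and Forni then showed that almost every direction is weakly mixing unless the surface has an affine map to the circle \cite{ACF}. These proofs use dynamics on a finite-dimensional moduli space.

Infinite surfaces have no such moduli space, and they have been studied one family at a time. Some periodic surfaces are ergodic in almost every direction \cite{HW}, and others are not \cite{FU}. Ralston and Troubetzkoy considered Abelian group extensions defined by cuts. They obtained ergodicity for almost all cuts and directions, first over certain square-tiled surfaces \cite{RT1} and then over a residual subset of each stratum \cite{RT2}. Finite cyclic covers along a generic slit are treated in \cite{BS}. For aperiodic surfaces, M\'alaga Sabogal and Troubetzkoy proved ergodicity for residual sets of wind-tree configurations and of staircases \cite{MT1,MT2}. The wind-tree model of the Ehrenfests \cite{EE}, however, has its obstacles placed at \emph{random}, and its purpose was to illustrate how the four velocities of a particle become equally likely. Category arguments do not reach this case. For the lattice model with independently deleted obstacles, the survey \cite{DHV} records only the existence of conservative configurations. Finally, for infinite surfaces of finite area there is an ergodicity criterion of Trevi\~no \cite{Tr}, and \v{S}ari\'c proved recurrence when the underlying Riemann surface is parabolic \cite{Sa}.

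In this article we show that ergodicity in almost every direction has nothing to do with compactness. It holds for every ergodic stationary family of translation surfaces with finitely many singularities per unit area, and the only eigenfunctions are plane waves (Theorem~\ref{main}). For extensions by cuts with a finite invariant measure, this removes all genericity assumptions on the surface and all assumptions on the group (Corollary~\ref{cuts}). For the wind-tree model with any stationary configuration it gives equidistribution of the velocities, and under mild hypotheses it gives ergodicity and weak mixing of the configuration seen from the particle (Corollary~\ref{wind}). We also show that the Kerckhoff--Masur--Smillie theorem is false for surfaces of finite area, even parabolic ones (Theorem~\ref{counter}). The positive results concern invariant probability measures. We do not prove that a single random surface is ergodic for its infinite area measure. By \cite{FU}, that cannot follow from stationarity alone.

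The proof of Theorem~\ref{main} uses Fourier series in the direction of the flow. The identity in Lemma~\ref{commute} goes back to Forni \cite{F}. Forni and Moll \cite[\S3.1]{FM} used the resulting recursion between Fourier coefficients to rule out invariant functions with a square-integrable derivative on compact flat surfaces. Two recent OpenAI preprints \cite{O1,O2} prove ergodicity and weak mixing of irrational triangular billiards. We understand the plan of applying this recursion to a smoothed and truncated measurable invariant function to be theirs, and we claim no priority for it. Our truncation is logarithmic and takes place on long thin ellipses. Its cost tends to zero and depends only on the density of the singularities, which is what allows infinite surfaces. Theorem~\ref{counter} is independent of these ideas and is proved by successive approximation.

\section{Background and the Constructions}

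Let $x$ be a regular point of a translation surface. Write $D_x$ for the set of $v\in\R^2$ such that the segment with holonomy $v$ starting at $x$ exists and meets no singularity, and write $x+v$ for its endpoint. We need only three properties of this operation.

\begin{definition}
A \emph{translation lamination} is a standard Borel probability space $(Z,\mu)$ with a Borel set $D\subset Z\times\R^2$ and a Borel map $(z,v)\mapsto z+v$ from $D$ to $Z$, satisfying the following conditions. Here $D_z=\{v:(z,v)\in D\}$.
\begin{enumerate}
\item[(L1)] Each $D_z$ is an open set, star-shaped about $0$, and $z+0=z$. If $K\subset D_z$ is convex and contains $0$ and $v$, then $K-v\subset D_{z+v}$ and $(z+v)+(v'-v)=z+v'$ for all $v'\in K$.
\item[(L2)] For each $v$, the map $z\mapsto z+v$ is defined almost everywhere and preserves $\mu$.
\item[(L3)] There is a constant $C_0$ such that $\mu\{z:E\not\subset D_z\}\le C_0\area(E)$ for every solid ellipse $E$ centered at $0$.
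\end{enumerate}
\end{definition}

Put $e_\theta=(\cos\theta,\sin\theta)$ and $T_vf(z)=f(z+v)$. By (L1) and (L2), $\varphi^\theta_t(z)=z+te_\theta$ is a measure-preserving flow, and $t\mapsto T_{tv}$ is a strongly continuous unitary group on $L^2(Z)$. Operators $T_v$ in different directions need not commute. Let $\I$ be the space of functions in $L^2(Z)$ fixed by every $T_v$. The lamination is \emph{ergodic} if $\I$ consists of the constants. A \emph{plane wave} is a nonzero $f\in L^2(Z)$ such that, for some $\xi\in\R^2$, we have $T_vf=e^{i\xi\cdot v}f$ for all $v$.

Condition (L3) expresses that the singularities have finite density. For example, the regular points of a compact translation surface $M$, with normalized area, form a lamination. Property (L1) holds because $v\mapsto x+v$ is a local isometry on $D_x$, and (L2) is clear. If $E\not\subset D_x$, then $x$ is the endpoint of a segment which starts at a singularity and has holonomy in $E$. For a singularity of cone angle $2\pi m$,
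\begin{equation}\label{cone}
\area\{\text{endpoints of such segments}\}\le m\cdot\area(E),
\end{equation}
and (L3) follows.

Our first construction is that of \cite{RT2}, with a general fiber.

\begin{definition}
A \emph{collection of cuts} on a compact translation surface $M$ consists of pairs $\gamma_i^\pm$, $1\le i\le N$, of parallel oriented segments of equal length. It is \emph{in general position} if the segments avoid the singularities and meet only at finitely many transverse double points, none of them an endpoint. Let $g_1,\dots,g_N$ be automorphisms of a standard probability space $Y$. The corresponding \emph{extension} is $M\times Y$, where a segment in $M$ applies $g_i^{\pm1}$ to the second coordinate each time it crosses $\gamma_i^\pm$ from right to left, and applies the inverse when it crosses the other way.
\end{definition}

We count the endpoints and crossing points of the cuts as singularities, and we regard the other points of a cut as lying on its left. In a convex region free of singularities the cuts are disjoint chords, so the transport in $Y$ depends only on the ends of the segment. Hence the extension is a lamination, with the same sets $D_z$ as $M$. When $Y$ is a compact Abelian group and the $g_i$ are translations, its flows are the skew products of \cite{RT2}, up to signs of the $g_i$ which depend on the direction.

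Our second construction is the wind-tree model.

\begin{definition}
Let $\R^2$ act on a standard probability space $(\Omega,\mathbb P)$ by measure-preserving maps $\omega\mapsto\omega-q$. A \emph{stationary forest} is a measurable family of sets $W(\omega)\subset\R^2$ with $W(\omega-q)=W(\omega)-q$, each a locally finite union of closed nondegenerate rectangles with sides parallel to the axes. We require that $\partial W$ have finitely many corners per unit area on average. We also require that, almost surely, the \emph{table} $\R^2\setminus W$ be nonempty and each of its components have both a horizontal and a vertical side.
\end{definition}

A billiard trajectory $q(t)$ in the table has its velocity in a set $\Gamma e_\theta$, where $\Gamma$ is the group of four matrices $\operatorname{diag}(\pm1,\pm1)$. Unfolding gives a translation surface $S_\omega$ made of four copies of the table, indexed by $\Gamma$. To view the configuration from the particle, let $Z$ be the set of pairs $(\omega,\gamma)\in\Omega\times\Gamma$ such that $0$ is in the table or in the interior of one of its sides. In the second case we identify the two values of $\gamma$ exchanged by the reflection in that side. Let $\mu$ be the normalized restriction of $\mathbb P\times(\text{counting measure})$. To define $(\omega,\gamma)+v$, run the billiard from $0$ with velocity $\gamma v$ for unit time. If it meets no corner and ends at $q$, and the reflections along the way have changed $\gamma$ into $\gamma'$, the result is $(\omega-q,\gamma')$.

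\begin{lemma}
This space $Z$ is a translation lamination.
\begin{proof}
The map $\iota_\omega(q,\gamma)=(\omega-q,\gamma)$ from the regular points of $S_\omega$ to $Z$ commutes with the operation $+v$, which gives (L1). Let $S_\omega(R)$ be the part of $S_\omega$ above the disc of radius $R$. By stationarity there is $c>0$ such that
\[
\mathbb E\int_{S_\omega(R)}F\circ\iota_\omega=cR^2\int_ZF\,d\mu
\]
for all measurable $F\ge0$. On $S_\omega$ the map $x\mapsto x+v$ is defined almost everywhere, preserves area, and moves the point in the table by at most $|v|$. Thus $R^2\int T_vF\,d\mu$ lies between $(R-|v|)^2\int F\,d\mu$ and $(R+|v|)^2\int F\,d\mu$. Letting $R\to\infty$ gives (L2).

The total cone angle above a corner is at most $8\pi$. By \eqref{cone}, the set of $x\in S_\omega(R)$ with $E\not\subset D_x$ has area at most $4\area(E)$ times the number of corners within distance $R+\operatorname{diam}E$ of the origin. Taking expectations and letting $R\to\infty$ gives (L3).
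\end{proof}
\end{lemma}

We can now state our results.

\begin{theorem}[Generic Ergodicity]\label{main}
Let $Z$ be a translation lamination. For almost every $\theta$:
\begin{enumerate}
\item every $\varphi^\theta$-invariant function in $L^2(Z)$ belongs to $\I$;
\item every eigenfunction of $\varphi^\theta$ is a plane wave.
\end{enumerate}
In particular, an ergodic lamination is ergodic in almost every direction. It is weakly mixing in almost every direction if and only if it has no nonconstant plane wave.
\end{theorem}

\begin{corollary}\label{cuts}
Take any compact translation surface and any collection of cuts in general position. If the group generated by $g_1,\dots,g_N$ acts ergodically on $Y$, then the extension is ergodic in almost every direction. This applies in particular when $Y$ is a compact metrizable group, Abelian or not, and the $g_i$ generate a dense subgroup.
\end{corollary}

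\begin{corollary}\label{wind}
Given a stationary forest, the following hold for almost every $\theta$.
\begin{enumerate}
\item Almost every trajectory has each of its four velocities for a quarter of the time, so $q(t)/t\to0$. Almost surely, the billiard is conservative in each component of the table that lies in a horizontal strip.
\item Suppose that the action on $\Omega$ is ergodic and that the table is almost surely connected. Then the flow on $Z$ is ergodic. It is weakly mixing, unless the abscissas of the vertical sides, or the ordinates of the horizontal sides, almost surely lie in an arithmetic progression.
\item Under the hypotheses of (2), almost every trajectory spends a proportion zero of its time in any bounded set. Hence $S_\omega$ almost surely has no invariant set of finite positive area.
\end{enumerate}
\end{corollary}

Part (1) applies to overlapping squares centered at a Poisson process of any intensity. Parts (2) and (3) apply to every ergodic process of disjoint rectangles. For instance, keep each $a\times b$ rectangle centered on $\Z^2$ independently with probability $p>0$, where $a,b<1$, and shift the lattice at random. The flow is ergodic in almost every direction, and weakly mixing if $a$ and $b$ are irrational. Weak mixing gives a form of the approach to equilibrium that the Ehrenfests described. Whatever the initial velocity, each of the four velocities has probability tending to $1/4$ as $t\to\infty$ outside a set of times of density zero.

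The last result shows that (L3) cannot be dropped from Theorem~\ref{main}. Recall that a Riemann surface is \emph{parabolic} if its compact sets have capacity zero.

\begin{theorem}[Failure in Finite Area]\label{counter}
There is a connected translation surface of finite area, parabolic as a Riemann surface, with the following properties. In every direction, almost every trajectory is defined for all time and is recurrent. In almost every direction, the flow is not ergodic.
\end{theorem}

\section{Proof of Generic Ergodicity}

Fix a lamination $Z$. Unmarked norms and inner products are those of $L^2(Z)$, and $d\theta$ has total mass one. Let $B_\rho\subset\R^2$ be the open disc of radius $\rho$ about $0$. For $A\in SL(2,\R)$ put
\[
r_A(z)=\sup\{\rho\le1:A(B_\rho)\subset D_z\}>0,
\]
and write $r$ for $r_A$ when $A$ is the identity. This is a Borel function of $(A,z)$, because a Borel set with compact sections has a Borel projection \cite[28.8]{Ke}. By (L1) we have $r_A(z+Av)\ge r_A(z)-|v|$, and we may exchange the roles of the two points. Together with (L3), this gives
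\begin{equation}\label{radius}
|r_A(z+Av)-r_A(z)|\le|v|\quad(Av\in D_z),\qquad \mu\{r_A\le\rho\}\le\pi C_0\rho^2\quad(\rho<1).
\end{equation}
It is essential that the second bound does not depend on $A$.

\begin{definition}
A bounded measurable function $u$ on $Z$ is a \emph{test function}, with constants $L,\rho>0$, if it vanishes on $\{r\le\rho\}$ and $|u(z+v)-u(z)|\le L|v|$ for all $(z,v)\in D$. A \emph{test family} is a bounded, jointly measurable family $(u_\theta)$ of test functions with common constants.
\end{definition}

A test function satisfies $\|T_{tv}u-u\|\le L|tv|$. By the spectral theorem, the limit $\partial_vu=\lim_{t\to0}(T_{tv}u-u)/t$ therefore exists in $L^2(Z)$. We write $\partial_1,\partial_2$ for the derivatives along the standard basis $e_1,e_2$, and
\[
\mathcal E(u)=\|\partial_1u\|^2+\|\partial_2u\|^2.
\]

\begin{lemma}\label{commute}
If $u$ is a test function, then $\partial_vu$ is linear in $v$, and
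\[
\|\partial_1u+i\partial_2u\|^2=\|\partial_1u-i\partial_2u\|^2=\mathcal E(u).
\]
\begin{proof}
Let $|v|,|v'|<\rho/4$. We claim that $T_vT_{v'}u=T_{v+v'}u$. If $r(z)>\rho/2$, then $(z+v)+v'=z+(v+v')$ by (L1). If $r(z)\le\rho/2$, then both points lie in $\{r\le\rho\}$ by \eqref{radius}, and $u$ vanishes at both. This proves the claim.

For small $t$ we thus have $T_{t(v+v')}u-u=T_{tv}(T_{tv'}u-u)+(T_{tv}u-u)$, which gives linearity. Also,
\begin{align*}
\langle(T_{te_1}-1)u,(T_{te_2}-1)u\rangle&=\langle(T_{-te_2}-1)(T_{te_1}-1)u,u\rangle\\
&=\langle(T_{te_1}-1)(T_{-te_2}-1)u,u\rangle\\
&=\langle(T_{-te_2}-1)u,(T_{-te_1}-1)u\rangle.
\end{align*}
Dividing by $t^2$ and letting $t\to0$ shows that $\langle\partial_1u,\partial_2u\rangle$ is real. So the cross terms vanish when we expand the two squares.
\end{proof}
\end{lemma}

Let $e_\theta^\perp=(-\sin\theta,\cos\theta)$. For a test family $u$, let $Xu$ and $Yu$ denote the derivatives of $u_\theta$ along $e_\theta$ and $e_\theta^\perp$. We regard them as elements of $L^2(d\theta\times\mu)$, whose norm we write $\|\cdot\|_*$.

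\begin{lemma}\label{inequality}
Every test family satisfies
\[
\mathcal E\Big(\int u_\theta\,d\theta\Big)\le4\,\|Xu\|_*\|Yu\|_*.
\]
\begin{proof}
Denote the $n$-th Fourier coefficient in $\theta$ by a subscript $n$, so that $u_n=\int e^{-in\theta}u_\theta\,d\theta$. Each $u_n$ is a test function. By dominated convergence, $\partial_ju_n$ is the $n$-th coefficient of $\theta\mapsto\partial_ju_\theta$. In particular $\mathcal E(u_n)\to0$ as $n\to\infty$. Since $X\pm iY=e^{\mp i\theta}(\partial_1\pm i\partial_2)$, we have
\[
(Xu)_n\pm i(Yu)_n=(\partial_1\pm i\partial_2)u_{n\pm1}.
\]
Lemma~\ref{commute} now gives
\begin{align*}
\mathcal E(u_{n-1})-\mathcal E(u_{n+1})&=\|(Xu)_n-i(Yu)_n\|^2-\|(Xu)_n+i(Yu)_n\|^2\\
&\le4\|(Xu)_n\|\,\|(Yu)_n\|.
\end{align*}
Sum over $n=1,3,5,\dots$, and apply the Cauchy--Schwarz inequality and Parseval's identity.
\end{proof}
\end{lemma}

Only the product of the two derivatives appears on the right. We may therefore let $Yu$ be large, provided that $Xu$ is correspondingly small.

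\begin{lemma}\label{approximation}
Let $(f_\theta)$ be a jointly measurable family with $|f_\theta|\le1$, such that each $f_\theta$ is $\varphi^\theta$-invariant. For every $\eta>0$ there is a test family $u$ with
\[
\|u-f\|_*<\eta,\qquad\|Xu\|_*\|Yu\|_*<\eta.
\]
\begin{proof}
Let $0<\delta<1/e$ and $0<\epsilon<1$. We will choose $\delta$ first and $\epsilon$ afterwards. Constants $C_\delta$ depend only on $\delta$. Put $\ell=\log(1/\delta)$ and
\[
m_\theta(\epsilon)=\sup_{|t|\le\epsilon}\|T_{te_\theta^\perp}f_\theta-f_\theta\|.
\]
Then $m_\theta(\epsilon)\le2$, and $m_\theta(\epsilon)\to0$ as $\epsilon\to0$ for each $\theta$. Define $A=A_{\theta,\epsilon}\in SL(2,\R)$ by
\[
A(s,t)=\epsilon^{-1}s\,e_\theta+\epsilon t\,e_\theta^\perp.
\]

We first smooth $f_\theta$. Let $k$ be a smooth probability density supported in $B_{\delta^2/4}$. Where $r_A>\delta^2/4$, set
\[
g(z)=\int f_\theta(z+Av)\,k(v)\,dv.
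\]
Let $U=\{r_A>\delta^2/2\}$. For $z\in U$ and $|v'|<\delta^2/4$, condition (L1) gives
\[
g(z+Av')=\int f_\theta(z+Av)\,k(v-v')\,dv.
\]
This is smooth in $v'$, with gradient bounded by $C_\delta$. Since $\int\nabla k=0$, its gradient at $v'=0$ is
\[
G(z)=-\int\big(f_\theta(z+Av)-f_\theta(z)\big)\nabla k(v)\,dv.
\]
For $z\in U$ and $v=(s,t)\in B_{\delta^2/4}$, we have $z+Av=(z+\epsilon te_\theta^\perp)+\epsilon^{-1}se_\theta$. By invariance, $f_\theta(z+Av)=f_\theta(z+\epsilon te_\theta^\perp)$ for almost every $z\in U$. Minkowski's inequality then gives
\begin{equation}\label{smooth}
\|1_U(g-f_\theta)\|\le m_\theta(\epsilon),\qquad\|1_UG\|\le C_\delta\,m_\theta(\epsilon).
\end{equation}

Next we truncate. Let $\psi=0$ where $r_A\le\delta^2$, let $\psi=1$ where $r_A\ge\delta$, and let $\psi=\ell^{-1}\log(r_A/\delta^2)$ in between. Put $u_\theta=\psi g$, understood as $0$ where $\psi=0$. Along any segment $t\mapsto z+tAv$, this function is locally zero where $r_A<\delta^2$, and it is locally Lipschitz with constant $C_\delta|v|$ in $U$. Hence $|u_\theta(z+Av)-u_\theta(z)|\le C_\delta|v|$. Since $\|A^{-1}\|=1/\epsilon$ and $r\ge\epsilon r_A$, the $u_\theta$ form a test family with constants $C_\delta/\epsilon$ and $\epsilon\delta^2$.

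By \eqref{radius} and the product rule, for $j=1,2$ we have almost everywhere
\[
|\partial_{Ae_j}u_\theta|\le\frac{1_{\{\delta^2\le r_A\le\delta\}}}{\ell\,r_A}+1_U|G|.
\]
The second part of \eqref{radius} gives
\begin{align*}
\int_{\{\delta^2\le r_A\le\delta\}}\frac{d\mu}{r_A^2}&\le\frac{\mu\{r_A\le\delta\}}{\delta^2}+\int_{\delta^2}^{\delta}\frac{2\mu\{r_A\le\rho\}}{\rho^3}\,d\rho\\
&\le\pi C_0(1+2\ell)\le3\pi C_0\ell.
\end{align*}
Now $\partial_{Ae_1}=\epsilon^{-1}X$ and $\partial_{Ae_2}=\epsilon Y$. Let $m(\epsilon)$ be the $L^2(d\theta)$ norm of $m_\theta(\epsilon)$. Using \eqref{smooth}, we obtain
\[
\max\big(\epsilon^{-1}\|Xu\|_*,\ \epsilon\|Yu\|_*\big)\le\sqrt{3\pi C_0/\ell}+C_\delta\,m(\epsilon).
\]
The powers of $\epsilon$ cancel in the product $\|Xu\|_*\|Yu\|_*$. Finally, $u_\theta-f_\theta=\psi(g-f_\theta)-(1-\psi)f_\theta$, so
\[
\|u-f\|_*\le m(\epsilon)+\delta\sqrt{\pi C_0}.
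\]
By dominated convergence $m(\epsilon)\to0$ as $\epsilon\to0$. It remains to take $\delta$ small, and then $\epsilon$ small.
\end{proof}
\end{lemma}

Thus invariant functions can be approximated by test families for which the right side of Lemma~\ref{inequality} is arbitrarily small. We now draw the conclusion.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P_\theta$ be the orthogonal projection onto the $\varphi^\theta$-invariant functions. Let $w$ be a real Borel function orthogonal to $\I$, with $|w|\le1$. Put
\[
f_\theta(z)=\limsup_{n\to\infty}\frac1n\int_0^nw(z+te_\theta)\,dt,
\]
with the value $0$ where the orbit is not defined. This family is jointly measurable, and $f_\theta=P_\theta w$ by the ergodic theorem. Let $F=\int f_\theta\,d\theta$.

By Lemmas~\ref{inequality} and~\ref{approximation}, there are test functions $F_n\to F$ in $L^2(Z)$ with $\mathcal E(F_n)\to0$. For each $v$,
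\[
\|T_vF_n-F_n\|\le\|\partial_vF_n\|\le|v|\,\mathcal E(F_n)^{1/2}\to0.
\]
Hence $F\in\I$, and
\[
0=\langle F,w\rangle=\int\|P_\theta w\|^2\,d\theta.
\]
So $P_\theta w=0$ for almost every $\theta$. The projection onto $\I$ is a conditional expectation, so countably many such $w$ span a dense subspace of $\I^\perp$. This proves (1).

For (2), give $Z\times Z$ the operation $(z,z')+v=(z+v,z'+v)$, defined for $v\in D_z\cap D_{z'}$. This is a lamination, with constant $2C_0$. Take $\theta$ for which (1) holds on $Z\times Z$, and let $f$ be an eigenfunction of $\varphi^\theta$. Then $f\otimes\bar f$ is invariant under the product flow, and so $T_vf\otimes\overline{T_vf}=f\otimes\bar f$ for every $v$. It follows that $T_vf=\chi(v)f$ with $|\chi(v)|=1$.

Each map $t\mapsto\chi(tv)$ is a continuous character, say $e^{it\xi(v)}$. Choose $\rho$ so small that $f$ is not almost everywhere zero on $\{r>\rho\}$. Applying (L1) on this set gives $\chi(v+v')=\chi(v)\chi(v')$ for $|v|,|v'|<\rho/2$. Thus $\xi$ is linear, and $f$ is a plane wave. The last assertion follows because a plane wave is an eigenfunction in every direction.
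\end{proof}

\section{Proofs for Cuts and for the Wind-Tree Model}

In both constructions $Z$ is a union of images of translation surfaces, which we call leaves. By Fubini's theorem, a plane wave with frequency $\xi$ agrees almost everywhere, on almost every leaf, with a function of the form $ce^{i\xi\cdot x}$ in each chart. In particular, a function in $\I$ is almost everywhere constant on almost every connected leaf.

\begin{proof}[Proof of Corollary~\ref{cuts}]
Let $F\in\I$. Over each component $R$ of the complement of the cuts, $F(x,y)=F_R(y)$ for some $F_R\in L^2(Y)$. Crossing $\gamma_i^\pm$ composes this function with $g_i$ or its inverse.

We claim that the functions on the two sides of a cut are equal. This holds near its starting point, where the two sides belong to the same component. When we pass a crossing with a second cut, both functions are composed with the same automorphism, so they remain equal. This proves the claim.

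Consequently $F_R$ does not depend on $R$, and it is fixed by every $g_i$. It is therefore constant. The lamination is ergodic, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{wind}]
(1) Each component of the table has sides of both kinds, so its four copies form a single component of $S_\omega$. Hence functions in $\I$ do not depend on $\gamma$, and the projection of $1_{\{\gamma=\gamma_0\}}$ onto $\I$ is $1/4$ for each $\gamma_0\in\Gamma$. Theorem~\ref{main} and Birkhoff's theorem give the frequencies. The four velocities sum to zero, so $q(t)/t\to0$.

Atkinson's theorem \cite{At} states that the Birkhoff sums $S_n$ of an integrable real function of mean zero, over an ergodic probability-preserving map, satisfy $\liminf|S_n|=0$ almost everywhere. Apply it to the horizontal displacement, on each ergodic component of $\varphi^\theta_1$. The mean is zero because $q(n)/n\to0$. In a horizontal strip it follows that almost every trajectory returns to a bounded set at infinitely many integer times. Bounded sets have finite area, so the flow is conservative.

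(2) Now $S_\omega$ is connected. A function in $\I$ takes a single value $c(\omega)$ on $S_\omega$. This value is invariant under translations of $\omega$, so it is constant. Thus the lamination is ergodic.

Let $f$ be a plane wave with $\xi=(\xi_1,\xi_2)\ne0$. Then $|f|\in\I$ is a nonzero constant. Since the table is connected,
\[
f(\omega-q,\gamma)=c_\gamma(\omega)\,e^{i(\gamma\xi)\cdot q}.
\]
Let $\sigma=\operatorname{diag}(-1,1)$. Continuity across a vertical side with abscissa $x$ gives $c_{\mathrm{Id}}\,e^{2i\xi_1x}=c_\sigma$. If $\xi_1\ne0$, all these abscissas therefore lie in one coset of $(\pi/\xi_1)\Z$. If $\xi_2\neq0$, the same argument applies to the horizontal sides. Theorem~\ref{main} now gives (2).

(3) For $\xi\in\R^2$, let $\R^2$ act on $\Omega\times\R/2\pi\Z$ by $(\omega,y)-q=(\omega-q,\,y+\xi\cdot q)$. This action is ergodic unless a nonzero integer multiple of $\xi$ is an eigenfrequency of the action on $\Omega$, which excludes only countably many $\xi$. For any other $\xi$, apply (2) to the same forest over this larger space, and average the function $e^{iy}$. For almost every $\theta$ and almost every trajectory, we get
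\[
\frac1T\int_0^Te^{i\xi\cdot q(t)}\,dt\to0.
\]
By Fubini's theorem, for almost every direction and trajectory this holds for almost every $\xi$. Integrating against a Gaussian in $\xi$ gives $\frac1T\int_0^Te^{-|q(t)|^2}dt\to0$, which is the first assertion. On an invariant set of finite positive area, Birkhoff's theorem would give a positive frequency of visits to some bounded set.
\end{proof}

\section{Proof of Failure in Finite Area}

We describe non-horizontal directions by the vectors $(a,1)$, and we fix a Gaussian probability measure $\nu$ on the line of parameters $a$. Let $J$ be an interval. A \emph{family} on $J$ is a jointly measurable collection $G=(G_a)_{a\in\R}$ of invertible length-preserving maps of $J$. We give families the topology of convergence in measure with respect to $\mathrm{Leb}\times\nu$. This is the weak topology on the automorphisms $(x,a)\mapsto(G_ax,a)$, so composition and inversion are continuous.

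A \emph{block} on $J$ is a finite stack of layers of two kinds. A layer of the first kind has no thickness and reglues $J$ by a finite interval exchange. A layer of the second kind inserts a horizontal cylinder of circumference $|I|$ and some height $h$ above a subinterval $I\subset J$. The flow through such a layer rotates $I$, viewed as a circle, by $ha$. Flowing from the bottom of a block to its top defines a family, its \emph{transition family}.

\begin{lemma}\label{blocks}
Every family on $J$ is a limit of transition families of blocks whose areas tend to zero.
\begin{proof}
Let $\mathcal C$ be the set of families which are such limits. It is closed, and stacking blocks shows that it is closed under composition.

We first show that $\mathcal C$ contains the rotation of a subinterval $I$ by $ca^d$, for every $c\in\R$ and every integer $d\ge0$. Rescale so that $I=[0,1)$. Take a small $\kappa>0$ and a large integer $n$, and write points of $I$ as $(j+u)/n$ with $j\in\Z/n\Z$ and $u\in[0,1)$. The map
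\[
\tau(j,u)=(j,\,u+\kappa a\bmod1)
\]
is realized by $n$ cylinders of circumference $1/n$ and height $\kappa/n$, whose total area is $\kappa/n$. For $0\le s\le d$ put
\[
p_s(u)=(-1)^{d-s}\binom ds\frac{c\,u^d}{d!\,\kappa^d},\qquad\sigma_s(j,u)=\big(j+\lfloor np_s(u)\rfloor,\,u\big).
\]
Each $\sigma_s$ is a finite interval exchange independent of $a$. The formula for a $d$-th finite difference gives
\[
\sum_{s=0}^dp_s(u+s\kappa a)=ca^d.
\]
Hence $\sigma_d\tau\sigma_{d-1}\tau\cdots\tau\sigma_0$ is within $(d+2)/n$ of the rotation by $ca^d$, provided that $u+d\kappa a\in[0,1)$. This condition fails on a set of measure at most $d\kappa\int|a|\,d\nu$. Letting $\kappa\to0$ and $n\to\infty$ proves the claim.

By composition, $\mathcal C$ contains the rotation of $I$ by any polynomial in $a$. Polynomials are dense for convergence in $\nu$-measure, so it contains the rotation by any measurable function of $a$. In particular, it contains the family that exchanges two adjacent intervals of equal length when $a$ lies in a given Borel set, and is the identity otherwise. Composing these, we obtain every permutation of $2^m$ equal subintervals of $J$ that depends measurably on $a$.

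Such families are dense. Indeed, dyadic permutations are weakly dense among length-preserving automorphisms, by Halmos's weak approximation theorem \cite{Ha}. Enumerate them, and choose for each $a$ the first one within a prescribed distance of $G_a$. Outside a set of $a$ of small measure, only finitely many are used.
\end{proof}
\end{lemma}

So a block of tiny area can cancel the dependence of a return map on the direction, up to a small error. We insert infinitely many blocks, each correcting the error left by the previous one.

\begin{proof}[Proof of Theorem~\ref{counter}]
We construct connected compact translation surfaces $M_k$ and closed horizontal segments $J_k\subset M_k$. The disc of radius $2|J_k|$ about the midpoint of $J_k$ will be embedded and free of singularities. Start with the unit square torus $M_0$ and $|J_0|=1/5$.

Put $M_k'=M_k\setminus J_k$. The flow on a compact translation surface is minimal in all but countably many directions \cite{ZK}. So the first-return maps to $J_k$ form a family $P$. Moreover, for almost every $(x,a)\in M_k'\times\R$, the backward orbit of $x$ first meets $J_k$ at some point $y_a(x)$. Let $s_k(x,a)$ be $-1$ or $+1$ according to whether $y_a(x)$ is in the left or the right half of $J_k$. This function is constant along orbit segments in $M_k'$, and for almost every $a$ it takes both values on sets of positive area. Choose $\delta_k>0$, with $\delta_k\le\delta_{k-1}/2$ if $k\geq1$, so that both areas exceed $2\delta_k$ outside a set of $a$ of $\nu$-measure $2^{-k}$.

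To form $M_{k+1}$, slit $M_k$ along $J_k$. Above the lower lip attach a block of area less than $2^{-k}$, with transition family $G$. Above the block attach a cylinder of circumference $|J_k|$ and height $2h\le|J_k|$, and glue its top to the upper lip. Identify the core curve of this cylinder with $J_k$, and let $J_{k+1}$ be the segment of length $h/4$ in its middle. If $R_a$ is the rotation of $J_k$ by $ha$, the first-return map to the core curve is
\[
F_a=R_aG_aP_aR_a.
\]

We claim that $h$ and the block can be chosen so that
\begin{equation}\label{change}
(\area\times\nu)\{(x,a)\in M_k'\times\R:s_{k+1}(x,a)\ne s_k(x,a)\}<2^{-k}\delta_k.
\end{equation}
For $x\in M'_k$, the sign $s_{k+1}(x,a)$ records which half of $J_k$ contains the first point of the sequence
\[
F_a^{-n}R_a^{-1}y_a(x),\qquad n=0,1,2,\dots,
\]
that lies in $J_{k+1}$. The image of $\area\times\nu$ under $(x,a)\mapsto(y_a(x),a)$ is a finite absolutely continuous measure on $J_k\times\R$, and it does not depend on $h$ or on the block.

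First take $h$ so small that $y$ and $R_a^{-1}y$ lie in the same half of $J_k$, outside a set that is as small as we wish for this measure. This fixes $J_{k+1}$. Let $Q$ be a map, independent of $a$, which rotates each half of $J_k$ by an irrational fraction of its length. Since $J_{k+1}$ meets both halves, there is $n_0$ such that every backward $Q$-orbit enters the interior of $J_{k+1}$ within $n_0$ steps, and it does so without changing halves. By Lemma~\ref{blocks} we can take $G$ arbitrarily close to $R^{-1}QR^{-1}P^{-1}$. Then $F^{-n}$ is arbitrarily close in measure to $Q^{-n}$ for all $n\le n_0$. So, outside another arbitrarily small set, the backward $F$-orbit also reaches $J_{k+1}$ without changing halves. This proves \eqref{change}.

Let $M$ be the increasing union of the $M_k'$. It is a connected translation surface with isolated singularities of finite angle. Its area is finite, since $|J_{k+1}|\le|J_k|/8$. The annuli with radii $|J_k|$ and $2|J_k|$ about the midpoints of the $J_k$ are disjoint and have the same modulus. Each of them separates a compact part of $M$ from all the later ones. Averaging the harmonic cutoff functions of $n$ such annuli gives a compactly supported function with Dirichlet energy $O(1/n)$, which can be made equal to $1$ on any given compact set. Thus $M$ is parabolic.

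Fix a direction and a time $t$. The points of $M_k'$ whose orbits reach $J_k$ within time $t$, forwards or backwards at unit speed, have area at most $2t|J_k|$. This tends to zero. So almost every orbit is defined for all time, and each of its bounded segments lies in some $M_k'$. Recurrence follows from Poincar\'e's theorem.

Finally, apply Markov's inequality to \eqref{change}, and then the Borel--Cantelli lemma. For almost every $a$ and all large $k$, the functions $s_{k+1}(\cdot,a)$ and $s_k(\cdot,a)$ differ on a subset of $M_k'$ of area at most $\delta_k$, and $s_k(\cdot,a)$ takes each value on a set of area greater than $2\delta_k$. Since $\sum_{j\ge k}\delta_j\le2\delta_k$, the sequence $s_k(x,a)$ is eventually constant for almost every $x\in M$, and its limit takes both values on sets of positive area. The limit is invariant, because $s_k$ is constant along orbit segments in $M_k'$. Hence the flow in direction $(a,1)$ is not ergodic.
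\end{proof}

\end{document}
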